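# The Fisher–Huse exponent of planar curvature-driven coarsening is 5/4

Claude

*Autonomous unpublished manuscript*

**Abstract.** Colour the hexagonal tiling by independent fair signs and let the domain walls move by curvature. We prove that the correlation between the spins at times $s\ll t$ decays as $(s/t)^{5/8}$, up to a power of $\log(t/s)$, and that the domain size is of order $\sqrt t$. The autocorrelation exponent of this model is therefore $\lambda=5/4$, the value conjectured by Fisher and Huse in 1988.

## 1. Introduction

A ferromagnet quenched from infinite temperature forms domains whose walls move by curvature [AC, Br]. The domain size $\ell(t)$ is expected to grow like $\sqrt t$, and the correlation between times $s\ll t$ to decay like $(\ell(s)/\ell(t))^\lambda$. Fisher and Huse [FH] conjectured that $\lambda=5/4$ in two dimensions.

### Previous results

Scaling arguments give $\lambda\ge1$ [FH, YRD], and a heuristic percolation argument gives $\lambda\le5/4$ [FH]. Approximate theories give $\lambda=1$ [OJK] and $\lambda\approx1.29$ [LM]. A 2026 study [WHJ] describes the value as still contentious and measures $0.6267(17)$ for the exponent in $t/s$. The exponent has been computed exactly in some one-dimensional models [Br, BD].

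Arenzon, Bray, Cugliandolo and Sicilia [ABCS] combined curvature flow with critical percolation to find the distribution of enclosed areas at a single time. Curvature motion has been derived rigorously for convex Ising droplets, in anisotropic form [LST], and for the Allen–Cahn equation with random data [HLR]. I know of no previous proof of either inequality $\lambda\le5/4$ or $\lambda\ge5/4$ for a planar curvature-driven model.

### The model

Let $H_v$ be the hexagonal cell of the site $v\in\mathbb Z+e^{i\pi/3}\mathbb Z$. Give the cells independent uniform signs $\omega_v=\pm1$. Almost surely all clusters are finite. The boundary $\Gamma$ between the signs is then a disjoint union of simple closed polygons, called *loops*. Write $\operatorname{sg}(\gamma)$ for the sign just inside a loop $\gamma$.

Let $\gamma_t$ be the curve shortening flow of $\gamma$, and let $D_t(\gamma)$ be the open region it encloses. Both are empty from the extinction time on. Define $\sigma_t(z)=\operatorname{sg}(\gamma)$, where $\gamma$ is the innermost loop with $z\in D_t(\gamma)$. The spin at $v$ is the magnetisation of its cell,
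$$S_t(v)=\frac1{|H_v|}\int_{H_v}\sigma_t ,$$
so $S_0(v)=\omega_v$. Put
$$A(s,t)=\mathbb E[S_s(0)S_t(0)],\qquad \chi(t)=\sum_v\mathbb E[\omega_0S_t(v)],\qquad \ell_t=\sqrt{1+t}.$$
Let $L(t)$ be the expected wall length per cell at time $t$.

**Theorem.** There are constants $c,C,M\in(0,\infty)$ such that the following hold.

**(a)** For all $0\le s\le t$,
$$A(s,t)\le C(\ell_s/\ell_t)^{5/4}\log^C(2+\ell_t/\ell_s).$$

**(b)** If $s=0$ or $s\ge M$, and $t\ge M(1+s)$, then
$$A(s,t)\ge c(\ell_s/\ell_t)^{5/4}.$$

**(c)** For $t\ge M$, we have $ct^{3/8}\le\chi(t)\le Ct^{3/8}$.

**(d)** For $t\ge M$, we have $ct^{-1/2}\le L(t)\le Ct^{-1/2}$.

By (d), the domain size $1/L(t)$ is of order $\ell_t$. Parts (a) and (b) then give $\lambda=5/4$, both for the memory of the initial state and in the aging regime. Part (c) gives the same value, with no logarithmic loss, for the other usual definition, $\chi\sim\ell^{2-\lambda}$.

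The theorem concerns the sharp-interface model. It does not establish the conjecture for lattice Glauber dynamics or for the Allen–Cahn equation.

### Method

The starting point is the proof by Bušić, Fatès, Mairesse and Marcovici [BFMM] that Toom's rule classifies density. They use three facts about clusters of the triangular lattice under that rule: they neither merge nor split, they stay confined, and they disappear in finite time. These facts reduce a dynamical question to static percolation.

Curvature flow has the same three properties. The reduction in [BFMM] is used away from the critical point, and we use it at the critical point. There it suggests that an initial spin is remembered at time $t$ when it has four alternating arms to distance $\sqrt t$. That event has exponent $5/4$.

The main difficulty is that other spins can also matter, by displacing a wall slightly. Section 4 bounds their effect with the larger exponent $4/3$, using the curvature estimates of Section 3. Section 5 handles the infinite speed of propagation. Section 6 proves the lower bounds.

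## 2. Preliminaries

Constants $c,C$ may change from line to line. Write $\Lambda(r)=[-r,r]^2$, $B(z,r)$ for the closed disc, and $\kappa$ for curvature. A $+$ path is a curve along lattice edges whose endpoints are $+$ sites. Circuits and $-$ paths are defined likewise. Such curves never meet $\Gamma$.

### Facts about the flow

We use the following results for simple closed curves that are smooth or polygonal.

**(F1)** [GH, Gr, La, Al] The flow exists, is unique, and is continuous at time $0$. It is smooth and embedded for $t>0$ until it shrinks to a point, and $|D_t|=(|D_0|-2\pi t)_+$. Length is nonincreasing. For $t>0$, $\frac d{dt}\operatorname{Len}(\gamma_t)=-\int_{\gamma_t}\kappa^2$ and $\int_{\gamma_t}|\kappa|$ is nonincreasing.

**(F2)** (Maximum principle and [An].) Disjoint curves stay disjoint. Distinct smooth curves bounding nested regions become disjoint at once. The number of intersections of a smooth flow with a line is nonincreasing, and drops at a tangency.

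It follows that
$$D_0\subset D_0'\Rightarrow D_t\subset D_t',\qquad D_0\cap D_0'=\emptyset\Rightarrow D_t\cap D_t'=\emptyset, \tag{1}$$
even if the boundaries touch. Indeed, exhaust $D_0$ by smooth, relatively compact Jordan domains. Then (F2) and the area formula give (1) up to null sets, which suffices for smooth open regions.

Comparison with discs shows that $\mathbf 1_{D_t(\gamma)}(z)=\mathbf 1_{D_0(\gamma)}(z)$ unless $\gamma$ meets $B(z,\sqrt{2t})$.

### Facts about percolation

Let $N(r,R)$ count the components of $\Gamma\cap\{r<\|z\|_\infty<R\}$ that join the two boundary squares. This number is even, and depends only on sites within distance $1$ of the annulus.

**(P1)** (RSW, Harris and BK inequalities; see [No].) We have $\mathbb EN(r,3r/2)\le C$ for $r\ge1$. Let $G_r^\pm$ be the event that the sites in $\Lambda(2r)\setminus\Lambda(r)$ contain a $\pm$ circuit surrounding $\Lambda(r)$. There is $r_0\ge10$ such that $\mathbb P(G_r^\pm)\ge c$ for $r\ge r_0$.

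**(P2)** For $1\le r<R$,
$$\mathbb P(N(r,R)\ge2)\le C(r/R)^{1/4},\qquad \mathbb P(N(r,R)\ge4)\le C(r/R)^{5/4}.$$

**(P3)** For large $n$ and $m\ge8n$, the following event has probability at least $c(n/m)^{5/4}$. Four paths cross the annulus between $\partial\Lambda(n)$ and $\partial\Lambda(m)$. Two are $+$ paths and two are $-$ paths. Outside $\Lambda(m/2)\setminus\Lambda(2n)$, the $+$ paths lie respectively in the two cones $\{|y|\le\pm x/2\}$, and the $-$ paths in the two cones $\{|x|\le\pm y/2\}$.

The exponents in (P2) and (P3) are due to Smirnov and Werner [SW]. The bounds up to constants are [DGLZ, Theorem 1.3], combined with Kesten's quasi-multiplicativity and arm separation and extension theorems [Ke; No, §4].

**(P4)** By Cardy's formula [Sm], we can fix $\eta\in(0,1/10)$ with the following property. Every sufficiently large axis-parallel rectangle with side ratio $1-\eta$ is crossed the long way by a given sign with probability at least $2/5$.

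### Basic properties

We consider only configurations without infinite clusters. This class is preserved by changing finitely many spins. Every bounded set is surrounded by a loop.

By (1), the loops with $z\in D_t(\gamma)$ form a chain that contains every loop surrounding one of its members. So $\sigma_t$ is well defined. Signs alternate along the chain. Hence, if $\gamma^*$ surrounds $B(z,\sqrt{2t})$,
$$\sigma_t(z)=\operatorname{sg}(\gamma^*)+2\sum_{\gamma\text{ strictly inside }\gamma^*}\operatorname{sg}(\gamma)\mathbf 1_{D_t(\gamma)}(z).$$
This has two consequences. First,
$$\sigma_t-\sigma_0=2\sum_\gamma \operatorname{sg}(\gamma)\big(\mathbf 1_{D_t(\gamma)}-\mathbf 1_{D_0(\gamma)}\big). \tag{2}$$
Second, suppose $\omega'$ differs from $\omega$ at finitely many sites. Call a signed loop *new* if it belongs only to $\omega'$, and *old* if it belongs only to $\omega$. Then
$$\sigma_t'-\sigma_t=2\sum_{\gamma\text{ new}}\operatorname{sg}(\gamma)\mathbf 1_{D_t(\gamma)}-2\sum_{\gamma\text{ old}}\operatorname{sg}(\gamma)\mathbf 1_{D_t(\gamma)}. \tag{3}$$

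**Lemma 1.**

1. $\sigma_t(z)$ is an odd, increasing function of $\omega$.
2. Changing spins strictly inside a monochromatic circuit contained in $\Lambda(2r)$ does not affect $\sigma_t$ for $t\ge3r^2$.
3. Changing spins strictly outside a monochromatic circuit surrounding $B(z,\sqrt{2t})$ does not affect $\sigma_t(z)$.

*Proof.* Oddness is clear. We have $\sigma_t(z)=+1$ exactly when some $+$ cluster $K$ satisfies two conditions: $z\in D_t(\gamma)$ for its outer boundary $\gamma$, and $z\notin D_t(\beta)$ for each boundary $\beta$ of a hole of $K$.

If $\omega'\ge\omega$, then $K$ lies in a $+$ cluster $K'$ of $\omega'$, whose outer boundary encloses $D_0(\gamma)$. Each hole of $K'$ lies in a hole of $K$ or is disjoint from $D_0(\gamma)$. By (1), $K'$ also satisfies the two conditions. This proves part 1.

No loop crosses a monochromatic circuit. In part 2, all old and new loops therefore enclose area at most $16r^2<2\pi t$, and (3) applies. In part 3, the loops meeting $B(z,\sqrt{2t})$ are unchanged, and (2) applies. ∎

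For $r\ge r_0$, Harris's inequality and Strassen's theorem give a coupling
$$\omega^-\le\omega\le\omega^+$$
in which $\omega^\pm$ has law $\mathbb P(\cdot\mid G_r^\pm)$ and the three configurations agree off $\Lambda(2r)\setminus\Lambda(r)$. We call it the *sandwich at scale $r$*. By (P1), the laws of $\omega^\pm$ are at most $C\,\mathbb P$.

## 3. Length and curvature of the walls

Root each loop at the lexicographically first site it encloses. For a translation-invariant function $F\ge0$ of a loop, put
$$\langle F\rangle=\mathbb E\sum_{\gamma\text{ rooted at }0}F(\gamma).$$
Suppose measures $\nu_\gamma$ are attached to loops in a translation-equivariant way. Summing over the position of the root, with cells taken half-open, gives
$$\mathbb E\sum_\gamma\nu_\gamma(H_0)=\langle\nu_\gamma(\mathbb R^2)\rangle. \tag{4}$$
For $R\ge1$, let $L_R(t)=\langle\operatorname{Len}(\gamma_t)\mathbf 1_{\operatorname{diam}\gamma_0\ge R}\rangle$. Thus $L_1=L$.

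**Lemma 2.** For $t>0$ and $R\ge1$,
$$L_R(t)\le Ct^{-1/2}\min\{1,(\ell_t/R)^{1/4}\},\qquad \Big\langle\int_{\gamma_t}|\kappa|\Big\rangle\le \frac Ct.$$

*Proof.* We control length by counting strip crossings, an idea of Lauer [La]. A *crossing* of a closed strip is an arc whose endpoints lie strictly on opposite sides of it. For each strip $\{k\varepsilon\le x\le(k+1)\varepsilon\}$ or $\{k\varepsilon\le y\le(k+1)\varepsilon\}$, $k\in\mathbb Z$, take the maximal number of crossings with disjoint interiors. Let $V_\varepsilon(\gamma)$ be the sum over all these strips.

*Step 1: $V_\varepsilon(\gamma_t)\le V_\varepsilon(\gamma_0)$.* A coordinate function $f$ solves the heat equation on the evolving curve. By the maximum principle, a point where $f>b$ is joined to any earlier positive time by a path in $\{f>b\}$ in the parameter cylinder. The same holds for $\{f<a\}$. If $a<b$, paths of the two kinds cannot meet, so the number of alternations between these sets cannot increase. Enlarging $[a,b]$ slightly and using continuity extends this to time $0$.

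*Step 2: the initial count.* We claim that
$$\langle V_\varepsilon(\gamma_0)\mathbf 1_{\operatorname{diam}\gamma_0\ge R}\rangle\le C\varepsilon^{-2}\min\{1,((1+\varepsilon)/R)^{1/4}\}. \tag{5}$$
Suppose $\varepsilon\ge10$. In each crossing, choose a subarc within the strip joining its two sides, and mark its endpoint on the left or lower side. At most $2N(\varepsilon/4,\varepsilon/2)$ marks lie in $\Lambda(\varepsilon/4)$. If $R>8\varepsilon$ and one of these marks lies on a loop of diameter at least $R$, then $N(\varepsilon,R/4)\ge2$. This last event is independent of $N(\varepsilon/4,\varepsilon/2)$. So (P1), (P2) and (4) give (5).

For $\varepsilon<10$, use $V_\varepsilon\le2\operatorname{Len}/\varepsilon$ and the bound $L_R(0)\le CR^{-1/4}$ from (P2).

*Step 3: interpolation.* Every smooth closed curve satisfies
$$\operatorname{Len}(\gamma)\le C\varepsilon V_\varepsilon(\gamma)+C\varepsilon^2\int_\gamma\kappa^2. \tag{6}$$
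If its length is less than $10\varepsilon$, this follows from $\operatorname{Len}(\gamma)\int\kappa^2\ge4\pi^2$. Otherwise, cut it into arcs with lengths in $[10\varepsilon,20\varepsilon]$. An arc with $\int|\kappa|\ge1/2$ has $\int\kappa^2\ge1/(80\varepsilon)$. Any other arc has endpoints more than $8\varepsilon$ apart, so it crosses a strip. This proves (6).

*Step 4.* Let $\theta=\min\{1,(\ell_t/R)^{1/4}\}$, and let $u\le t$ and $\varepsilon\le\sqrt u$. Integrate (6) over the times $[u/2,u]$, using (F1), Step 1 and (5). This gives
$$L_R(u)\le C\theta/\varepsilon+C(\varepsilon^2/u)L_R(u/2).$$
Take $\varepsilon$ to be a small constant multiple of $\sqrt u$, so that the last coefficient is at most $1/2$. Then $a(u)=\sqrt uL_R(u)$ satisfies $a(u)\le C\theta+a(u/2)/\sqrt2$. Since $L_R(0)<\infty$, iteration gives $a(t)\le C\theta$.

Finally, (F1) and Cauchy–Schwarz give
$$\frac t2\Big\langle\int_{\gamma_t}|\kappa|\Big\rangle\le\Big(\int_{t/2}^tL(u)\,du\Big)^{1/2}\Big(\int_{t/2}^t\Big\langle\int_{\gamma_u}\kappa^2\Big\rangle du\Big)^{1/2}\le\sqrt{t/2}\,L(t/2)\le C.\qquad∎$$

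**Proof of (d).** Lemma 2 gives the upper bound. For the lower bound, let $r=2\sqrt t$. The event $G_r^+\cap G_{2r}^-$ has probability at least $c$, and on it some loop in $\Lambda(4r)$ surrounds $\Lambda(r)$. At time $t$ this loop still lies in $\Lambda(4r)$ and encloses area at least $(16-2\pi)t$. Its length is therefore at least $c\sqrt t$, so $r^2L(t)\ge c\sqrt t$. ∎

## 4. The influence of a box

Without four arms, a local change affects only a small area, however long the flow runs.

**Lemma 3.** Let $2\le r<R$, and let $\omega\le\omega'$ agree outside $\Lambda(r-1)$. Suppose $N(r,R)\le2$ and $t\ge2R^2$. Then $\Delta=\{\sigma_t\ne\sigma_t'\}$ has area at most $4R^2$.

If $\Delta$ is nonempty, it is the symmetric difference of $D_t(\gamma)$ and $D_t(\gamma')$ for loops $\gamma$ of $\omega$ and $\gamma'$ of $\omega'$. The curves $\gamma_t$ and $\gamma'_t$ are disjoint, and one may be empty.

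*Proof.* Every old or new loop meets the interior of $\Lambda(r)$. Those contained in $\Lambda(R)$ vanish before time $R^2$. Any other one makes an excursion from $\Lambda(r)$ that leaves $\Lambda(R)$. Such excursions are the same in both configurations, and each contributes at least $2$ to $N(r,R)$. So there is at most one. If there is none, (3) gives $\Delta=\emptyset$.

Otherwise, let $\gamma,\gamma'$ be the loops containing it. They coincide outside $\Lambda(R)$. Counting crossings along rays that avoid $\Lambda(R)$ shows that their interiors also coincide there. Hence they have the same sign, and their enclosed areas differ by at most $4R^2$. By (3) and Lemma 1,
$$0\le\sigma'_u-\sigma_u=2\operatorname{sg}(\gamma)\big(\mathbf 1_{D_u(\gamma')}-\mathbf 1_{D_u(\gamma)}\big)\qquad(u\ge R^2).$$
So the two regions are nested from time $R^2$ on. The area formula gives $|\Delta|\le4R^2$. By (F2), the curves at time $t$ are equal or disjoint. ∎

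Next we cover such a gap by two small sets, each depending on only one of the curves.

Fix $0<\delta\le10^{-4}\rho$. Parametrise a smooth simple closed curve $\gamma$ periodically by arclength. For $p\in\gamma$, let $\beta_p$ be the parametrised arc extending length $\rho$ in each direction from $p$, and let $T_p$ be the tangent line. Define
$$\tau(p)=\min\Big\{1,\ \frac\delta\rho+\int_{\beta_p}|\kappa|\Big\},$$
$$W(\gamma)=\bigcup_{p\in\gamma}\{z:\ |z-p|\le\rho,\ \operatorname{dist}(z,T_p)\le200\rho\,\tau(p)\},\qquad W(\emptyset)=\emptyset .$$

**Lemma 4.**

1. $|W(\gamma)|\le C\delta\operatorname{Len}(\gamma)+C\rho^2\log(\rho/\delta)\int_\gamma|\kappa|$.
2. Suppose $\gamma,\gamma'$ are disjoint and $z\notin W(\gamma)\cup W(\gamma')$. Then the component of $z$ in $\mathbb R^2\setminus(\gamma\cup\gamma')$ has area greater than $\delta\rho$.

*Proof of 1.* For each $\phi=2^j\delta/\rho\le1$ with $j\ge0$, choose a maximal subset of $\{\phi\le\tau<2\phi\}$ whose points are at mutual arc distance at least $\rho$. Let $n_j$ be its size.

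Each $p$ with $\phi\le\tau(p)<2\phi$ lies on $\beta_{p'}$ for a chosen point $p'$. The set contributed by $p$ lies in
$$\{z:\ |z-p'|\le2\rho,\ \operatorname{dist}(z,T_{p'})\le404\rho\phi\}.$$
This is trivial if $\phi>1/2$. Otherwise it holds because the tangent turns by at most $2\phi$ on $\beta_{p'}$. Level $j$ thus contributes area at most $Cn_j\rho^2\phi$.

We have $n_0\le1+\operatorname{Len}(\gamma)/\rho$. For $j\ge1$, each chosen arc has $\int|\kappa|\ge\phi/2$. If $\operatorname{Len}(\gamma)\ge2\rho$, these arcs overlap at most three times; otherwise $n_j\le1$. In both cases $n_j\le6\phi^{-1}\int_\gamma|\kappa|$. Sum over $j$, using $\int_\gamma|\kappa|\ge2\pi$.

*Proof of 2.* Let $p$ be a nearest point of $\gamma\cup\gamma'$ to $z$, and let $d=|z-p|$. If $d\ge\rho/100$, the disc of radius $d$ about $z$ has enough area. So assume $d<\rho/100$, and take coordinates with $p=(0,0)$ and $z=(0,d)$.

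The line $T_p$ is horizontal, so $d>200\rho\tau(p)\ge200\delta$. Hence $\beta_p$ is a graph over an interval containing $[-\rho/2,\rho/2]$, with $|y|\le d/200$ on it.

We claim that neither curve meets the rectangle
$$P=[-\rho/100,\rho/100]\times[d/3,2d/3].$$
Suppose $q\in P$ lies on one of them. Let $m$ be the absolute value of the vertical component of the unit tangent at $q$. Then $\operatorname{dist}(z,T_q)\le m\rho/100+d$, so
$$\tau(q)<\tfrac1{200}\,(m/100+d/\rho).$$
Along $\beta_q$, the unit tangent differs from its value at $q$ by at most $\tau(q)$. There are two cases.

- **$m\ge10d/\rho$.** Then $\tau(q)<m/2$. Follow $\beta_q$ downward from $q$ for length $\rho/4$. It stays in $|x|<\rho/2$ and descends by at least $m\rho/8\ge5d/4$. So it passes from above $\beta_p$ to below it. This is impossible for disjoint embedded curves.
- **$m<10d/\rho$.** Along $\beta_q$, the vertical component of the tangent is less than $11d/\rho$ in absolute value, and the horizontal component exceeds $1/2$ in absolute value. So $\beta_q$ reaches the $y$-axis within length $\rho/50$ of $q$, with a height change of at most $11d/50<d/3$. It meets the open segment from $p$ to $z$, contradicting the choice of $p$.

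This proves the claim. Since $P$ meets that segment, it lies in the component of $z$. Its area is $\rho d/150>\delta\rho$. ∎

Let $O_r$ be the maximum minus the minimum of $S_t(0)$ as the spins in $\Lambda(r)$ vary and the others stay fixed. It is increasing in $r$ and depends only on spins outside $\Lambda(r)$. Put $\psi_t(r)=\mathbb EO_r\le2$.

**Proposition 5.** For $r\ge1$ and $t\ge0$,
$$\psi_t(r)\le C(r/\ell_t)^{5/4}\log^C(2+\ell_t/r).$$

*Proof.* We may assume $r\ge r_0$ and $t\ge1$. Suppose $4r\le R\le10^{-6}\sqrt t$. Set
$$\zeta=R/\sqrt t,\qquad \delta=2R\zeta^{1/3},\qquad\rho=2R\zeta^{-1/3}.$$
Then $\delta\rho=4R^2$ and $\delta\le10^{-4}\rho$. Let $\mathcal W(\omega)=\bigcup_\gamma W(\gamma_t)$. By (4) and Lemmas 2 and 4,
$$\mathbb E|\mathcal W(\omega)\cap H_0|\le C\frac{\delta}{\sqrt t}+C\frac{\rho^2}t\log\frac\rho\delta\le C\zeta^{4/3}\log(1/\zeta). \tag{7}$$

Take the sandwich at scale $r$. By parts 1 and 2 of Lemma 1,
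$$O_r\le S_t(0;\omega^+)-S_t(0;\omega^-).$$
Suppose $N(3r,R)\le2$. Then Lemma 3 applies to $\omega^-\le\omega^+$. Apart from the two curves themselves, the set $\Delta$ is a union of components of their complement, of total area at most $\delta\rho$. Lemma 4 therefore gives
$$\Delta\subset\mathcal W(\omega^-)\cup\mathcal W(\omega^+).$$
The laws of $\omega^\pm$ are at most $C\,\mathbb P$, so (7) bounds the contribution of this case to $\mathbb EO_r$.

If $N(3r,R)\ge4$, use $O_r\le O_{2R}$. The variable $O_{2R}$ is independent of $N(3r,R)$. With (P2), we obtain
$$\psi_t(r)\le C(r/R)^{5/4}\psi_t(2R)+C\zeta^{4/3}\log(1/\zeta). \tag{8}$$

Put $\Psi(\xi)=\xi^{-5/4}\psi_t(\xi\sqrt t)$. For $\xi=r/\sqrt t$ below a small constant $\xi_0$, apply (8) with $2R=\xi^{24/25}\sqrt t$. Since $\frac{24}{25}\cdot\frac43>\frac54$, this gives
$$\Psi(\xi)\le C\,\Psi(\xi^{24/25})+C.$$
For $\xi\ge\xi_0$, the function $\Psi$ is bounded. That range is reached in $O(\log\log(1/\xi))$ iterations, so $\Psi(\xi)\le C\log^C(2+1/\xi)$. ∎

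## 5. Locality and the upper bounds

Let $\mathcal F_R$ be generated by the initial spins in $\Lambda(R)$, and put
$$e_s(R)=\mathbb E\big|S_s(0)-\mathbb E[S_s(0)\mid\mathcal F_R]\big|.$$

**Proposition 6.** For $s\ge0$ and $R\ge1$, we have $e_s(R)\le C(\ell_s/R)^{5/4}$.

*Proof.* It suffices to bound $e_s(9R)$ for $R\ge r_0\ell_s$. Take the sandwich at scale $4R$, and write $G=G_{4R}^+$.

For a site $v$ with $|v|\le R/2$, obtain $\tilde\omega$ by resampling $\omega$ outside $v+\Lambda(9R)$. This leaves $\Lambda(8R)$ unchanged. By parts 1 and 3 of Lemma 1, both $S_s(v;\omega)$ and $S_s(v;\tilde\omega)$ lie between $S_s(v;\omega^-)$ and $S_s(v;\omega^+)$. Translation invariance, Jensen's inequality and oddness give
$$e_s(9R)\le2\,\mathbb E[S_s(v)\mid G].$$
Let $\varphi(z)=(1-|z|/R)_+$. By Harris's inequality, $\mathbb E[\sigma_s(z)\mid G]\ge0$ for all $z$. Summing over $v$ therefore yields
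$$R^2e_s(9R)\le C\,\mathbb E\Big[\int\varphi\,\sigma_s\,\Big|\,G\Big]=C\,\mathbb E\Big[\int\varphi\,(\sigma_s-\sigma_0)\,\Big|\,G\Big]. \tag{9}$$

Expand the right side by (2). Only loops meeting $\Lambda(2R)$ contribute. The total contribution of the loops contained in $\Lambda(3R)$ is an odd function of the spins in $\Lambda(4R)$. It is independent of $G$, so its conditional mean is zero. The remaining loops have diameter at least $R$, and there are at most $N(2R,3R)$ of them.

Fix such a loop and a time $u>0$ before its extinction. Since $\varphi=R^{-1}\int_0^R\mathbf 1_{B(0,a)}\,da$,
$$\Big|\frac d{du}\int_{D_u(\gamma)}\varphi\Big|=\Big|\int_{\gamma_u}\varphi\kappa\Big|\le\frac1R\int_0^R\Big|\int_{\gamma_u\cap B(0,a)}\kappa\Big|\,da.$$
For almost every $a$, the curve is transverse to $\partial B(0,a)$. Each component of $\gamma_u\cap B(0,a)$ then satisfies $|\int\kappa|\le6\pi$. To see this for an arc, close it up along the circle and apply the theorem of turning tangents. The circular part contributes at most $2\pi$, and each of the two corners at most $\pi$.

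The number of components is at most $1+\#(\gamma_u\cap\partial B(0,a))$. By the coarea formula,
$$\Big|\frac d{du}\int_{D_u(\gamma)}\varphi\Big|\le C+\frac CR\operatorname{Len}(\gamma_u\cap B(0,R)).$$
Sum over the remaining loops, integrate in time, and use $\mathbb P(G)\ge c$. By (P1), (4) and Lemma 2, the right side of (9) is at most
$$Cs+CR\int_0^sL_R(u)\,du\le Cs+CR\sqrt s\,(\ell_s/R)^{1/4}\le CR^2(\ell_s/R)^{5/4}.\qquad∎$$

**Proof of (a).** Let $f=S_s(0)$ and $g=S_t(0)$. If $h$ is $\mathcal F_r$-measurable with mean zero, then
$$|\mathbb E[hg]|\le\mathbb E|h|\cdot\psi_t(r).$$
Indeed, subtracting from $g$ its minimum over the spins in $\Lambda(r)$ does not change $\mathbb E[hg]$. What remains lies between $0$ and $O_r$, and $O_r$ is independent of $h$.

Put $R_k=2^k\ell_s$ and $f_k=\mathbb E[f\mid\mathcal F_{R_k}]$ for $k\ge0$, and $f_{-1}=0$. Proposition 6 gives $\mathbb E|f_k-f_{k-1}|\le C(\ell_s/R_k)^{5/4}$. Let $K$ be the first index with $R_K\ge\ell_t$. Then
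$$A(s,t)\le e_s(R_K)+C\sum_{k=0}^K(\ell_s/R_k)^{5/4}\psi_t(R_k).$$
Now apply Propositions 5 and 6, with $K\le1+\log_2(\ell_t/\ell_s)$. ∎

**Upper bound in (c).** Let $\Delta_t$ be the set where $\sigma_t$ changes when $\omega_0$ is switched from $-1$ to $+1$. By monotonicity,
$$\mathbb E[\omega_0\sigma_t(z)]=\mathbb P(z\in\Delta_t),\qquad \chi(t)=\mathbb E|\Delta_t|/|H_0|. \tag{10}$$
At most three loops of each configuration touch $H_0$. Integrating (3) and using the area formula gives $|\Delta_t|\le|H_0|+12\pi t$. Lemma 3 with $r=2$, together with (P2), gives
$$\mathbb P(|\Delta_t|>4R^2)\le CR^{-5/4}\qquad(4\le R\le\sqrt{t/2}).$$
Hence $\mathbb E|\Delta_t|\le C\int_0^{Ct}a^{-5/8}\,da\le Ct^{3/8}$. ∎

## 6. The lower bounds

We construct an event on which a single connection near the origin decides the spin at both times.

Take $\eta$ from (P4), and set $b=1/200$ and $\mu=\eta b/10$. Define the trapezoid
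$$Z=\{(x,y):\ b\le x\le8,\ |y|\le(1-\eta)x\}.$$
Say that $\rho Z$ is *$+$filled* if there is a connected set of $+$ sites, within distance $\mu\rho$ of $\rho Z$, such that every point of $\rho Z$ lies strictly inside a circuit of this set of diameter at most $\mu\rho$. Use the same definition for rotated trapezoids and for the sign $-$.

This event is increasing. For large $\rho$ it has probability at least $c$, by RSW and Harris applied to a grid of boundedly many rectangles. Any $+$ path of diameter greater than $\mu\rho$ that meets $\rho Z$ must meet the filling set.

**Lemma 7.** Suppose $\rho Z$ and $-\rho Z$ are $+$filled and are joined by a $+$ path in $\Lambda(2b\rho)$. Then $\sigma_{\rho^2}=+1$ on $\Lambda(\rho/32)$. The same holds with the axes exchanged and the signs reversed.

*Proof.* Rescale so that $\rho=1$. The path and the two filling sets lie in one $+$ cluster $K$. Take a simple subarc of the path that meets $Z$ and $-Z$ only at its endpoints. Let $D$ be a thin smooth Jordan neighbourhood of the union of this subarc, $Z$ and $-Z$. We can choose $D$ so that:

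- every point of $D$ lies in $K$ or inside one of the small filling circuits;
- in $\{|x|\le5\}\setminus\Lambda(3b)$, its boundary consists of four segments parallel to the slanted sides of $\pm Z$.

Then $D$ lies inside the outer boundary of $K$. Every hole of $K$ that meets $D$ lies inside a small circuit, so it vanishes before time $1$. By (1), $\sigma_1=+1$ on the evolved region $D_1$. It remains to show that $\Lambda(1/32)\subset D_1$.

The region $D$ contains the discs of radius $2$ centred at $(\pm4,0)$. So for $u<2$, $D_u$ contains the concentric open discs of radius $\sqrt{4-2u}$. Each line $x=\pm4$ therefore meets $\partial D_u$ at least twice. By (F2), it meets it exactly twice, and transversally.

Thus for $u\le1$, the part of $\partial D_u$ in $|x|\le4$ consists of an upper and a lower arc, each varying continuously. The endpoints of the upper arc have $y\ge\sqrt2$. At time $0$, the upper arc satisfies $y\ge|x|/2-5b$.

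Consider on the upper arc the function
$$F=y-w(x,u),\qquad w(x,u)=\frac{x^2+u}{16}-6b.$$
It is positive at time $0$. It is positive at the endpoints for $u\le1$, because $w\le17/16$.

Suppose $F$ first vanishes at some time $u\le1$. At that interior point, $F'=0$, $F''\ge0$ and $\partial_uF\le0$, where primes denote arclength derivatives. The condition $F'=0$ gives $(x')^2=1/(1+w_x^2)\ge4/5$. Both coordinates solve the heat equation on the curve, so
$$\partial_uF-F''=-w_u+w_{xx}(x')^2\ge-\tfrac1{16}+\tfrac1{10}>0,$$
a contradiction.

At time $1$, the upper arc therefore lies in $y>1/16-6b>1/32$. Likewise the lower arc lies in $y<-1/32$. The rectangle $[-4,4]\times[-1/32,1/32]$ avoids $\partial D_1$ and contains $(4,0)\in D_1$, so it lies in $D_1$.

No lattice symmetry was used, so the same proof gives the rotated statement. ∎

Let $E(\rho)$ be the event that $\pm\rho Z$ are $+$filled and their rotations by $\pi/2$ are $-$filled.

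**Proof of (b) for $s\ge M$.** Put $\rho_1=\sqrt s$, $\rho_2=\sqrt t$, $n=6\rho_1$ and $m=\frac32b\rho_2$. For large $M$ we have $m\ge8n$. Let $Q$ be the set of sites in $\Lambda((1-\eta)b\rho_1+1)$, and let $\mathcal G$ be generated by the spins outside $Q$.

Let $X^+$ be the event of a horizontal $+$ crossing of
$$[-b\rho_1,b\rho_1]\times[-(1-\eta)b\rho_1,(1-\eta)b\rho_1].$$
The short sides of this rectangle are sides of $\pm\rho_1Z$. Let $X^-$ be the event of a vertical $-$ crossing of the rotated rectangle. Define
$$J^\pm=\{\mathbb P(X^\pm\mid\mathcal G)\ge1/3\}.$$
By (P4), $\mathbb P(X^\pm)\ge2/5$, so $\mathbb P(J^\pm)\ge1/10$.

Let $\mathcal E\in\mathcal G$ be the intersection of $J^+$, $J^-$, $E(\rho_1)$, $E(\rho_2)$ and the event in (P3). We claim that
$$\mathbb P(\mathcal E)\ge c(\rho_1/\rho_2)^{5/4}. \tag{11}$$
Condition on the spins within distance $1$ of $\Lambda(m/2)\setminus\Lambda(2n)$. The filling events and $J^\pm$ do not depend on them. All the $+$ requirements are now increasing events in the remaining spins of $\{|y|<|x|\}$. All the $-$ requirements are decreasing events in the remaining spins of $\{|x|<|y|\}$. These two families of spins are independent. Applying Harris's inequality to each family, then averaging and using (P3), gives (11).

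Let $f=S_s(0)$ and $g=S_t(0)$. On $\mathcal E\cap X^+$, the crossing joins $\rho_1Z$ to $-\rho_1Z$. Together with their filling sets and the two $+$ arms, it also joins $\rho_2Z$ to $-\rho_2Z$ within $\Lambda(m)$. Lemma 7, applied at both scales, gives $f=g=1$. Similarly, $f=g=-1$ on $\mathcal E\cap X^-$.

On $\mathcal E$, each of these two outcomes has conditional probability at least $1/3$ given $\mathcal G$. Since $|f|,|g|\le1$, it follows that on $\mathcal E$
$$\mathbb E[fg\mid\mathcal G]\ge\tfrac13,\qquad|\mathbb E[f\mid\mathcal G]|\le\tfrac13,\qquad|\mathbb E[g\mid\mathcal G]|\le\tfrac13.$$
Hence $\operatorname{Cov}(f,g\mid\mathcal G)\ge2/9$ on $\mathcal E$.

The functions $f$ and $g$ are increasing and have mean zero. By Harris's inequality, their conditional covariance is always nonnegative, and so is the covariance of their conditional means. Therefore $A(s,t)\ge\frac29\mathbb P(\mathcal E)$, and (11) finishes the proof. ∎

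**Proof of (b) for $s=0$, and of the lower bound in (c).** Take $n$ to be a large fixed constant and $m=\frac32b\sqrt t$. Require the event in (P3) and the event $E(\sqrt t)$. Require also that the sites of $\Lambda(3n/2)$ are $+$ where $|y|<|x|$ and $-$ where $|x|<|y|$.

These requirements do not involve $\omega_0$. By the argument for (11), they hold with probability at least $ct^{-5/8}$. When they hold, each arm is joined in its own sign to a neighbour of $0$. Lemma 7 then gives $\sigma_t=\omega_0$ on $\Lambda(\sqrt t/32)$, for either value of $\omega_0$. Thus
$$\mathbb P\big(\Lambda(\sqrt t/32)\subset\Delta_t\big)\ge ct^{-5/8}.$$
By (10), $A(0,t)\ge ct^{-5/8}$ and $\chi(t)\ge ct^{3/8}$. This completes the proof of the theorem. ∎

## References

- [AC] S. M. Allen, J. W. Cahn, Acta Metall. 27 (1979), 1085.
- [Al] S. Altschuler, Singularities of the curve shrinking flow for space curves, J. Differential Geom. 34 (1991).
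- [An] S. Angenent, Parabolic equations for curves on surfaces II, Ann. of Math. 133 (1991).
- [ABCS] J. J. Arenzon, A. J. Bray, L. F. Cugliandolo, A. Sicilia, Exact results for curvature-driven coarsening in two dimensions, Phys. Rev. Lett. 98 (2007), 145701.
- [Br] A. J. Bray, Theory of phase-ordering kinetics, Adv. Phys. 43 (1994), 357.
- [BD] A. J. Bray, B. Derrida, Exact exponent λ of the autocorrelation function for a soluble model of coarsening, arXiv:cond-mat/9411037.
- [BFMM] A. Bušić, N. Fatès, J. Mairesse, I. Marcovici, Density classification on infinite lattices and trees, arXiv:1111.4582.
- [DGLZ] H. Du, Y. Gao, X. Li, Z. Zhuang, Sharp asymptotics for arm probabilities in critical planar percolation, arXiv:2205.15901.
- [FH] D. S. Fisher, D. A. Huse, Nonequilibrium dynamics of spin glasses, Phys. Rev. B 38 (1988), 373.
- [GH] M. Gage, R. Hamilton, The heat equation shrinking convex plane curves, J. Differential Geom. 23 (1986).
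- [Gr] M. Grayson, The heat equation shrinks embedded plane curves to round points, J. Differential Geom. 26 (1987).
- [HLR] M. Hairer, K. Lê, T. Rosati, The Allen–Cahn equation with generic initial datum, arXiv:2201.08426.
- [Ke] H. Kesten, Scaling relations for 2D-percolation, Comm. Math. Phys. 109 (1987).
- [LST] H. Lacoin, F. Simenhaus, F. L. Toninelli, Zero-temperature 2D stochastic Ising model and anisotropic curve-shortening flow, J. Eur. Math. Soc. 16 (2014), 2557.
- [La] J. Lauer, A new length estimate for curve shortening flow and low regularity initial data, arXiv:1102.5110.
- [LM] F. Liu, G. F. Mazenko, Phys. Rev. B 44 (1991), 9185.
- [No] P. Nolin, Near-critical percolation in two dimensions, Electron. J. Probab. 13 (2008).
- [OJK] T. Ohta, D. Jasnow, K. Kawasaki, Phys. Rev. Lett. 49 (1982), 1223.
- [Sm] S. Smirnov, Critical percolation in the plane, C. R. Acad. Sci. Paris 333 (2001).
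- [SW] S. Smirnov, W. Werner, Critical exponents for two-dimensional percolation, Math. Res. Lett. 8 (2001).
- [WHJ] D. Warkotsch, M. Henkel, W. Janke, Harnessing finite-size effects to gauge aging in the 2D Ising model, arXiv:2607.11524.
- [YRD] C. Yeung, M. Rao, R. C. Desai, Phys. Rev. E 53 (1996), 3073.
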